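\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremint}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{OQ}{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\curl}{curl}

\title{Uniqueness of bounded entropy solutions to Temple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded entropy solutions to one-dimensional systems of conservation laws of Temple class. If every field is genuinely nonlinear or linearly degenerate, we show that the entropy solution is unique for data of arbitrary size, and that it is given by a formula of Hopf--Lax type. No bound on the total variation, trace property or Oleinik condition is assumed. For general fields we prove existence for all data and uniqueness for data of small oscillation. We also prove uniqueness for the Leroux system, vacuum included, which was left open by Fritz and T\'oth. The proofs combine the potentials of the system into planar maps whose Jacobian has a sign, following an idea of Tione from the study of polyconvex energies.
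\end{abstract}

\maketitle

\noindent{\sc MSC (2020): 35L65, 35A02, 35D40, 35F21.}

\section{Introduction}

Consider the Cauchy problem for a system of $n$ conservation laws,
\begin{equation}\label{CL}
\partial_tU+\partial_xF(U)=0\ \text{ in }S\doteq\R\times(0,\infty),\qquad U(\cdot,0)=U_0,
\end{equation}
where $F:\mathcal U\to\R^n$ is smooth and $\mathcal U\subset\R^n$ is open and convex. The system is of \emph{Temple class} \cite{TEM} if there is a smooth diffeomorphism $w=(w_1,\dots,w_n)$ of $\mathcal U$ onto a product of open intervals such that, for every $i$,
\begin{equation}\label{T}\tag{T}
Dw_i\,DF=\lambda_i\,Dw_i,\quad\text{and each level set of $w_i$ is the intersection of $\mathcal U$ with a hyperplane.}
\end{equation}
The main examples come from chromatography and electrophoresis, see \cite[Ch. 13]{SERB}. We do not ask the speeds $\lambda_i$ to be distinct. We fix arbitrary compact intervals $I_i=[a_i,b_i]\subset w_i(\mathcal U)$ with $a_i<b_i$, and we consider solutions with values in
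\[
E\doteq w^{-1}(I_1\times\dots\times I_n).
\]
For $c\in I_i$, let $\bar U_i(c)\doteq w^{-1}(a_1,\dots,a_{i-1},c,a_{i+1},\dots,a_n)$, let $\ell_i(c)$ be a smooth positive multiple of $Dw_i(\bar U_i(c))$, and set
\[
\eta_{i,c}(U)\doteq\ell_i(c)\cdot(U-\bar U_i(c)),\qquad q_{i,c}(U)\doteq\ell_i(c)\cdot(F(U)-F(\bar U_i(c))).
\]
Both functions vanish on $\{w_i=c\}$. An \emph{entropy solution} is a weak solution $U\in L^\infty(S,E)$ of \eqref{CL} such that
\begin{equation}\label{ENT}
\partial_t|\eta_{i,c}(U)|+\partial_x\big(\sgn(\eta_{i,c}(U))\,q_{i,c}(U)\big)\le0\ \text{ in }\mathcal D'(S),\quad\text{for all $i$ and all }c\in I_i.
\end{equation}
For $n=1$ these are Kruzhkov's inequalities \cite{KRU}. For systems they appear in \cite{SER,JPP}. They follow from the usual requirement that all smooth convex entropies be dissipated, and they are equivalent to it in the strictly hyperbolic case, see Remark \ref{rem:all}.

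Every weak solution has a Lipschitz \emph{potential} $V$, with $\partial_xV=U$ and $\partial_tV=-F(U)$, whose initial value $V_0$ is a primitive of $U_0$. Combining the components of $V$ with the independent variables, we obtain the functions
\begin{equation}\label{phi}
\phi_{i,c}(x,t)\doteq\ell_i(c)\cdot\big(V(x,t)-x\bar U_i(c)+tF(\bar U_i(c))\big),
\end{equation}
which satisfy $\partial_x\phi_{i,c}=\eta_{i,c}(U)$ and $\partial_t\phi_{i,c}=-q_{i,c}(U)$. Suppose for a moment that $U$ is $C^1$. Then $w_i(U)$ has a constant value $c_i$ along the $i$-th characteristic joining $(x,t)$ to a point $(y_i,0)$. The gradient of $\phi_{i,c_i}$ vanishes on this curve, so
\[
\phi_{i,c_i}(x,t)=\phi_{i,c_i}(y_i,0),\qquad i=1,\dots,n.
\]
These $n$ linear equations determine $V(x,t)$ once the $c_i$ and $y_i$ are known. This integrability of smooth solutions is classical \cite{SERB,AF}. A bounded solution has no characteristics in this sense, and it has remained open whether \eqref{ENT} selects a single solution. Our main result is that it does. We call the $i$-th field \emph{monotone} if $\partial\lambda_i/\partial w_i$ does not change sign on $E$. In that case, replacing $w_i$ by $-w_i$ if needed, we always assume $\partial\lambda_i/\partial w_i\ge0$. Genuinely nonlinear and linearly degenerate fields are monotone.

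\begin{theoremint}\label{thm:main}
Assume \eqref{T} and that all fields are monotone. For every $U_0\in L^\infty(\R,E)$ there is exactly one entropy solution. For each $(x,t)\in S$, the value $V(x,t)$ of its potential is the only $Z\in\R^n$ such that
\begin{equation}\label{HL}
\max_{y\in\R}\ \min_{c\in I_i}\ \ell_i(c)\cdot\big(Z-V_0(y)-(x-y)\bar U_i(c)+tF(\bar U_i(c))\big)=0,\qquad i=1,\dots,n.
\end{equation}
Moreover, there is $C=C(F,E)$ such that the potentials of any two entropy solutions satisfy
\begin{equation}\label{STAB}
\sup_{S}|V-\tilde V|\le C\sup_{\R}|V_0-\tilde V_0|.
\end{equation}
\end{theoremint}

For $n=1$, \eqref{HL} is the Hopf--Lax formula. As an example with $n$ genuinely nonlinear fields, take the Langmuir system of chromatography,
\[
F_j(U)=\frac{k_jU_j}{1+U_1+\dots+U_n},\qquad U\in(0,\infty)^n,\quad 0=k_0<k_1<\dots<k_n.
\]
Here the $w_i\in(k_{i-1},k_i)$ are the zeros of $c\mapsto 1/c+\sum_jU_j/(c-k_j)$, and $\lambda_i=w_i\prod_j(w_j/k_j)$. Theorem \ref{thm:main} covers all measurable data that are bounded and bounded away from zero, and \eqref{HL} reads
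\[
\max_{y\in\R}\ \min_{c\in I_i}\Big(\frac{x-y}{c}-t+\sum_{j=1}^n\frac{V_j(x,t)-V_j(y,0)}{c-k_j}\Big)=0 .
\]

Let us compare Theorem \ref{thm:main} with earlier work. Temple systems are well understood in $BV$, see \cite{LT,SER,DG,HEI,BB}. For bounded data, entropy solutions were obtained by compensated compactness in \cite{HEI,JPP}. The closest result to ours is due to A. Bressan and P. Goatin \cite{BG}. For strictly hyperbolic, genuinely nonlinear Temple systems they constructed a semigroup in $L^\infty$, and they showed that a weak solution is one of its trajectories if and only if it satisfies a one-sided Lipschitz bound of Oleinik type. That bound forces the solution to be locally $BV$ for $t>0$, and it was not known to follow from the entropy inequalities. S. Bianchini \cite{BIA} extended the semigroup to linearly degenerate fields, identifying its trajectories as limits of front tracking. Uniqueness in $L^\infty$ without such a bound was known in special situations, such as Riemann data \cite{CF}, or systems that split into a scalar law and transport equations \cite{ACFS}.

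For general systems, the available uniqueness theorems assume small variation \cite{BDL} or strong traces \cite{CKV}. S. Krupa \cite{KRP} recently showed by convex integration that one strictly convex entropy does not give uniqueness in $L^\infty$, see also \cite{PSY}. In the setting of Theorem \ref{thm:main}, at most $n$ entropy inequalities are enough, see Corollary \ref{cor:finite}.

If some fields are not monotone, we only need the corresponding Riemann invariants to have small oscillation.

\begin{theoremint}\label{thm:gen}
Assume \eqref{T}. For every $U_0\in L^\infty(\R,E)$ there is an entropy solution. Moreover, there are $\omega,C>0$, depending only on $F$, $w$ and $E$, with the following property. Suppose that, for each field that is not monotone, $w_i(U_0)$ and $w_i(\tilde U_0)$ have essential oscillation at most $\omega$. Then any two entropy solutions with data $U_0$ and $\tilde U_0$ satisfy \eqref{STAB}. In particular, the entropy solution with datum $U_0$ is unique.
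\end{theoremint}

The lack of a uniqueness theorem in $L^\infty$ is felt in the theory of interacting particle systems, where entropy inequalities can be derived but Oleinik bounds are not available. J. Fritz and B. T\'oth \cite{FT} showed that a two-component lattice gas converges, along subsequences, to the set of entropy solutions of the Leroux system
\begin{equation}\label{LER}
\partial_t\rho+\partial_x(\rho u)=0,\qquad\partial_tu+\partial_x(\rho+u^2)=0,\qquad\rho\ge0,
\end{equation}
and they left uniqueness open. For this system \eqref{ENT} becomes
\begin{equation}\label{LENT}
\partial_t|\rho+cu-c^2|+\partial_x\big((u+c)|\rho+cu-c^2|\big)\le0,\qquad c\in\R .
\end{equation}
Condition \eqref{T} holds for $\rho>0$, but the Riemann invariants degenerate at $(\rho,u)=(0,0)$. The method can nevertheless be adapted.

\begin{theoremint}\label{thm:ler}
Two bounded weak solutions of \eqref{LER} that satisfy \eqref{LENT} and have the same initial datum coincide.
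\end{theoremint}

Behind these results there is a description of entropy solutions in terms of the functions \eqref{phi}. Given $\Lambda>0$, we say that $f\in C(\overline S)$ satisfies the \emph{minimum principle} if
\begin{equation}\label{MP}
f(x,t)\ge\min_{|y-x|\le\Lambda(t-s)}f(y,s)\qquad\text{for all }x\in\R,\ 0\le s<t.
\end{equation}
We call $f$ \emph{causal} if both $f$ and $-f$ satisfy \eqref{MP}.

\begin{theoremint}\label{thm:char}
Assume \eqref{T} and let $\Lambda$ be sufficiently large. Let $V\in\Lip(\overline S,\R^n)$ satisfy $\partial_xV\in E$ a.e. Then $V$ is the potential of an entropy solution if and only if all the functions $\phi_{i,c}$ are causal.
\end{theoremint}

Our starting point is an idea of R. Tione \cite{TIO}. To study $\curl(\beta Du)=0$ with $\beta$ merely bounded, he writes $\beta Du=Dv$ and assembles components of $u$ and $v$ into a map whose Jacobian has a sign. In the coordinates given by this map, each remaining component depends on one variable only. In our problem the relevant map is $(-\partial_c\phi_{i,c},\phi_{i,c})$, whose Jacobian has a sign whenever the $i$-th field is monotone. If the field is linearly degenerate, then $\phi_{i,c}$ depends only on the first of the coordinates $(-\partial_c\phi_{i,c},t)$. For a general monotone field it is nonincreasing in the second, however rough the other Riemann invariants are. This gives the inequality $\le$ in \eqref{HL} for every weak solution. The opposite inequality comes from \eqref{ENT}, and replaces the backward characteristics of \cite{DG}.

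We borrow several other ideas. Property \eqref{MP} is a viscosity inequality in the sense of \cite{CL}. We derive it with the test function used by De Lellis, Otto and Westdickenberg \cite{DOW} for Burgers' equation, and the converse relies on the structure of level sets proved in \cite{ABC}. For Theorem \ref{thm:gen} we double the variables with a penalization adapted to the equation, in the spirit of Lions and Souganidis \cite{LS}.

Section \ref{s:tools} collects these tools, and Section \ref{s:exact} contains Theorem \ref{thm:char} and all the uniqueness proofs. In Section \ref{s:approx} we turn to approximate solutions. Causality is preserved by uniform limits, so no compensated compactness is needed to obtain the following result, which includes the existence statements above.

\begin{theoremint}\label{thm:approx}
Assume \eqref{T}. Weak-$*$ limits of sequences of entropy solutions are entropy solutions. For every $U_0\in L^\infty(\R,E)$, the Lax--Friedrichs approximations \eqref{LF} take values in $E$, and their weak-$*$ limit points are entropy solutions with datum $U_0$. Under the uniqueness assumptions of Theorem \ref{thm:main} or \ref{thm:gen}, the whole family converges weakly-$*$.
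\end{theoremint}

One case is not settled by our method.

\begin{OQ}
Can the smallness assumption on the non-monotone fields be removed from Theorem \ref{thm:gen}?
\end{OQ}

\subsection{Notation}
Points of $\overline S$ are written $z=(x,t)$, and $Df=(f_x,f_t)$. Lipschitz functions need not be bounded. A vector $\xi=(\xi_x,\xi_t)$ is a \emph{subgradient} of $f$ at $z_0$ if $f(z)\ge f(z_0)+\xi\cdot(z-z_0)+o(|z-z_0|)$. When one field is fixed we drop the index $i$, and write $\eta_c,q_c,\phi_c,\ell(c)$ and $I=[a,b]$.

\section{Changes of variables and minimum principles for Lipschitz functions}\label{s:tools}

We begin with the one-sided version of the change of variables in \cite{TIO}.

\begin{lemma}\label{lem:inv}
Let $\chi,f\in\Lip(\overline S)$ and $\kappa>0$ satisfy
\[
\chi_x\ge\kappa,\qquad\det D(\chi,f)=\chi_xf_t-\chi_tf_x\le0\qquad\text{a.e. in }S.
\]
Then each level set of $\chi$ is a curve $x=X(t)$, $t\ge0$, with $\Lip X\le\|\chi_t/\chi_x\|_\infty$, and $t\mapsto f(X(t),t)$ is nonincreasing.
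\end{lemma}

\begin{proof}
The difference quotients of $\chi(\cdot,t)$ are at least $\kappa$ for a.e.\ $t$, hence for all $t$. So $\Theta\doteq(\chi,t)$ is a bi-Lipschitz map of $\overline S$ onto itself, with inverse of the form $(r,t)\mapsto(X(r,t),t)$. Bi-Lipschitz maps preserve null sets, so the chain rule gives, a.e.,
\[
\partial_tX=-\frac{\chi_t}{\chi_x}\circ\Theta^{-1},\qquad\partial_t(f\circ\Theta^{-1})=\frac{\det D(\chi,f)}{\chi_x}\circ\Theta^{-1}\le0 .
\]
The two assertions follow for a.e.\ $r$, and then for every $r$ by continuity.
\end{proof}

The next lemma is standard in the theory of viscosity solutions.

\begin{lemma}\label{lem:equiv}
For $f\in C(\overline S)$ the following are equivalent:
\begin{enumerate}[(i)]
\item $f$ satisfies \eqref{MP};
\item $\xi_t+\Lambda|\xi_x|\ge0$ for every subgradient $\xi$ of $f$ at a point of $S$;
\item if $\zeta$ is smooth and $f-\zeta$ has a local minimum at $z_0\in S$, then $\zeta_t(z_0)+\Lambda|\zeta_x(z_0)|\ge0$.
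\end{enumerate}
\end{lemma}

\begin{proof}
Assume (i), and let $\xi$ be a subgradient at $(x,t)$. If $y$ attains the minimum in \eqref{MP}, then
\[
0\ge f(y,s)-f(x,t)\ge-(\xi_t+\Lambda|\xi_x|)(t-s)+o(t-s)\quad\text{as }s\uparrow t .
\]
This proves (ii), which clearly implies (iii).

Assume (iii). Fix $x$ and $0\le s<t<\tau$, and let
\[
B(x',t')\doteq\Lambda(\tau-t')-\sqrt{(x'-x)^2+\eps^2},
\]
with $\eps>0$ so small that $B(x,t)>0$. The function $f+\eps/B$ attains its minimum on $\{B>0,\ t'\ge s\}$. Since $B_t+\Lambda|B_x|<0$, condition (iii) with $\zeta=-\eps/B$ shows that the minimum point lies on $\{t'=s\}$. Letting $\eps\to0$ and then $\tau\downarrow t$ gives \eqref{MP}.
\end{proof}

\begin{corollary}\label{cor:causal}
Let $f\in\Lip(\overline S)$ be causal.
\begin{enumerate}[(1)]
\item At every point of $S$ where $f$ is differentiable, $|f_t|\le\Lambda|f_x|$.
\item If $O\subset S\cap\{t<\tau\}$ is open and bounded, and $f=h$ on $\partial O\cap\{t<\tau\}$ for a constant $h$, then $f=h$ in $O$.
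\item If $f(\cdot,0)$ is nondecreasing, then so is $f(\cdot,t)$ for every $t>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is Lemma \ref{lem:equiv}(ii) for $\pm f$. For (2), Lemma \ref{lem:equiv}(iii) shows that $\pm f+\eps/(\tau-t)$ attains its minimum over $\overline O\cap\{t<\tau\}$ on $\partial O$. Then let $\eps\to0$.

For (3), suppose that $x_1<x_2$ and $d\doteq f(x_1,t)-f(x_2,t)>0$. Go back to time $0$ in $m$ equal steps. By causality, at each step we can move both points by at most $\Lambda t/m$, so that the value of $f$ does not decrease at the first point and does not increase at the second. The two points then stay at distance at least $d/\Lip f$. For large $m$ they keep their order, which contradicts the monotonicity of $f(\cdot,0)$.
\end{proof}

We now pass from entropy inequalities to minimum principles.

\begin{lemma}\label{lem:entmp}
Let $O\subset S$ be open, $f\in\Lip(O)$ and $H,K\in L^\infty(O)$. Assume that
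\[
|K|\le\Lambda H\ \text{ a.e.},\qquad Hf_t+Kf_x\ge0\ \text{ a.e.},\qquad\partial_tH+\partial_xK\le0\ \text{ in }\mathcal D'(O),
\]
and that $Df=0$ a.e.\ on $\{H=0\}$. Then the condition in Lemma \ref{lem:equiv}(iii) holds at every $z_0\in O$.
\end{lemma}

\begin{proof}
Suppose that $f-\zeta$ has a local minimum at $z_0$ and $\zeta_t(z_0)+\Lambda|\zeta_x(z_0)|<0$. Subtract $|z-z_0|^2$ from $\zeta$ and add a constant. We may then assume that, on a closed ball $\overline B\subset O$ centered at $z_0$, we have $\zeta_t+\Lambda|\zeta_x|<0$ and $f\ge\zeta$, with equality exactly at $z_0$.

For small $\delta>0$, the function $\psi\doteq(\delta-f+\zeta)^+$ is Lipschitz and compactly supported in $B$. Testing the differential inequality with it, we get
\[
0\le\int_B H\psi_t+K\psi_x\le\int_{B\cap\{\psi>0\}}H\zeta_t+K\zeta_x\le\int_{B\cap\{\psi>0\}}H\,(\zeta_t+\Lambda|\zeta_x|).
\]
Hence $H=0$ a.e.\ near $z_0$, and $f$ is constant there. Then $\zeta$ has a local maximum at $z_0$, so $D\zeta(z_0)=0$, a contradiction.
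\end{proof}

For the converse we use the following result, which is contained in \cite[Theorem 2.5]{ABC}.

\begin{theorem}\label{thm:ABC}
Let $f:\R^2\to\R$ be Lipschitz with compact support. For a.e.\ $h\in\R$, the set $\{f=h\}$ has finite length, $f$ is differentiable with $Df\ne0$ at $\mathcal H^1$-a.e.\ point of it, and up to an $\mathcal H^1$-null set it is a disjoint union of at most countably many simple closed Lipschitz curves.
\end{theorem}

\begin{lemma}\label{lem:mpent}
If $f\in\Lip(\overline S)$ is causal, then $\partial_t|f_x|-\partial_x(\sgn(f_x)f_t)\le0$ in $\mathcal D'(S)$.
\end{lemma}

\begin{proof}
Let $Q\Subset S$ be an open rectangle and let $0\le\psi\in C_c^\infty(Q)$. By Corollary \ref{cor:causal}(1), wherever $Df$ exists and is not zero, the vector $e\doteq\sgn(f_x)(-f_t,f_x)/|Df|$ is the unit vector orthogonal to $Df$ with positive time component. By the coarea formula,
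\begin{equation}\label{coarea}
\int_Q\psi_t|f_x|-\psi_x\sgn(f_x)f_t=\int_\R\int_{Q\cap\{f=h\}}D\psi\cdot e\,d\mathcal H^1\,dh .
\end{equation}
We must show that this is nonnegative. Apply Theorem \ref{thm:ABC} to $f$ multiplied by a cutoff equal to $1$ near $\overline Q$, and fix a level $h$ for which its conclusions hold. In particular, $Q\cap\{f=h\}$ has empty interior. By Corollary \ref{cor:causal}(2), none of the closed curves lies entirely in $Q$. So, up to a null set, $Q\cap\{f=h\}$ is a countable disjoint union of simple open arcs with endpoints on $\partial Q$.

Let $\sigma(r)=(x(r),t(r))$ parametrize such an arc by arclength. We claim that there are no $r_1<r_0<r_2$ with $t(r_0)<\min\{t(r_1),t(r_2)\}$. Otherwise some subarc has two distinct endpoints on a line $\{t=\tau\}$ and lies strictly below that line in between. Together with the segment joining its endpoints, it bounds a Jordan domain in $Q\cap\{t<\tau\}$. By Corollary \ref{cor:causal}(2), $f=h$ in this domain, which is impossible.

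Hence $t(r)$ is nondecreasing up to some $r_*$, possibly an endpoint, and nonincreasing afterwards. Since $\dot\sigma=\pm e$ a.e., we have $\dot\sigma=e$ before $r_*$ and $\dot\sigma=-e$ after it. As $\psi$ vanishes at the endpoints, the arc contributes $2\psi(\sigma(r_*))\ge0$ to the inner integral in \eqref{coarea}.
\end{proof}

\section{Exact solutions}\label{s:exact}

We first record the consequences of \eqref{T} that we need.

\begin{lemma}\label{lem:str}
Assume \eqref{T}.
\begin{enumerate}[(1)]
\item On $\mathcal U$, $\eta_{i,c}$ has the sign of $w_i-c$. Moreover, $E=\{U\in\R^n:\eta_{i,a_i}(U)\ge0\ge\eta_{i,b_i}(U)\text{ for all }i\}$.
\item We have $q_{i,c}=s_{i,c}\,\eta_{i,c}$, with $s_{i,c}(U)$ smooth in $(c,U)\in I_i\times E$. If the $i$-th field is monotone, then $\partial_cs_{i,c}\ge0$.
\item The positive factor in $\ell_i(c)$ can be chosen so that $\partial_c\eta_{i,c}<0$ on $I_i\times E$.
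\item There is $C_0$ with the following property. If $Z\in\R^n$ and $m\ge0$ satisfy $\min_{c\in I_i}\ell_i(c)\cdot(\pm Z)\le m$ for all $i$ and both signs, then $|Z|\le C_0m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{T}, $\{w_i=c\}=\mathcal U\cap\{\eta_c=0\}$. The sets $\{w_i>c\}$ and $\{w_i<c\}$ are connected, so the sign of $\eta_c$ on them can be read off near $\bar U_i(c)$. It follows that $E$ is the intersection of $\mathcal U$ with the convex polyhedron in the statement. Being compact and relatively open in the polyhedron, $E$ coincides with it.

(2) On $\{w_i=c\}$ the vector $\ell(c)$ is a positive multiple of $Dw_i$, so $Dq_c=\lambda_i\ell(c)$ there. This is normal to the level set, which is connected, hence $q_c=0$ on it.

Given $U\in E$, let $U^c$ be the state with $w_i(U^c)=c$ and $w_j(U^c)=w_j(U)$ for $j\neq i$. The $w_j$, $j\ne i$, are constant on the segment from $U$ to $U^c$. Hence $DF\,(U-U^c)=\lambda_i\,(U-U^c)$ along it, and
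\[
F(U)-F(U^c)=s_c(U)(U-U^c),\qquad s_c(U)\doteq\int_0^1\lambda_i\big(U+\theta(U^c-U)\big)\,d\theta .
\]
Multiplying by $\ell(c)$ and using $\eta_c(U^c)=q_c(U^c)=0$, we find $q_c=s_c\eta_c$. As $c$ increases, the point $U+\theta(U^c-U)$ moves along a coordinate line in the direction of increasing $w_i$. So $\partial_cs_c\ge0$ for a monotone field.

(3) Differentiating the identity $\eta_{w_i(U)}(U)=0$ gives $\ell(c)+\partial_c\eta_c(U)\,Dw_i(U)=0$ at $c=w_i(U)$. Thus $\partial_c\eta_c<0$ wherever $\eta_c=0$. For fixed $c$, both $\eta_c$ and $\partial_c\eta_c$ are affine in $U$. So $(\eta_c,\partial_c\eta_c)(E)$ is a compact convex subset of $\R^2$ that misses the half-line $\{0\}\times[0,\infty)$.

Separating the two sets, we find $\alpha\in\R$ and $\beta\ge0$ with $\alpha\eta_c+\beta\,\partial_c\eta_c<0$ on $E$. Since $\eta_c$ vanishes somewhere on $E$, we have $\beta>0$, and we may take $\beta=1$. The inequality persists for nearby $c$ and is preserved by convex combinations of $\alpha$. A partition of unity therefore gives a smooth $\alpha(c)$ for which it holds on $I\times E$. Now multiply $\ell(c)$ by $\exp\int_a^c\alpha$.

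(4) By the intermediate value theorem there are $c_i\in I_i$ with $|\ell_i(c_i)\cdot Z|\le m$. The vectors $\ell_i(c_i)$ are nonzero multiples of the $Dw_i$ at the point $w^{-1}(c_1,\dots,c_n)$. So they form a basis, and we conclude by compactness of $I_1\times\dots\times I_n$.
\end{proof}

None of our theorems depends on the positive factor in $\ell_i(c)$, so from now on we choose it as in (3). We also fix $\Lambda>0$ with
\begin{equation}\label{Lambda}
|s_{i,c}|\le\Lambda\quad\text{and}\quad|\partial_cq_{i,c}|\le\Lambda|\partial_c\eta_{i,c}|\qquad\text{on }I_i\times E,\text{ for all }i.
\end{equation}

\begin{remark}\label{rem:all}
For smooth $\psi\ge0$, consider
\begin{equation}\label{HK}
H_{i,\psi}\doteq\int_{I_i}|\eta_{i,c}|\,\psi(c)\,dc,\qquad K_{i,\psi}\doteq\int_{I_i}s_{i,c}|\eta_{i,c}|\,\psi(c)\,dc .
\end{equation}
Then $DH_{i,\psi}=\int\sgn(w_i-c)\,\ell_i(c)\psi(c)\,dc$ and $DK_{i,\psi}=DH_{i,\psi}\,DF$. So \eqref{HK} is a smooth convex entropy pair on $E$, and letting $\psi$ concentrate at a point we recover the pairs in \eqref{ENT}.

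Conversely, let $H$ be a smooth convex entropy and assume that the $\lambda_i$ are distinct. Since $D^2H\,DF$ is symmetric, $D^2H=\sum_ih_i\,Dw_i\otimes Dw_i$ with $h_i\ge0$. In the coordinates $w$ this says that $\partial_{w_i}(DH)=2\psi_i\,\ell_i(w_i)$ with $\psi_i\ge0$. Equality of mixed derivatives and the independence of the $\ell_i(w_i)$ force $\psi_i$ to depend on $w_i$ only. Hence $H-\sum_iH_{i,\psi_i}$ is affine, and \eqref{ENT} implies the entropy inequality for $H$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $V$ be the potential of an entropy solution $U$. Apply Lemma \ref{lem:entmp} with $f=\pm\phi_c$, $H=|\eta_c(U)|$ and $K=s_c(U)|\eta_c(U)|$, for which $Hf_t+Kf_x=0$. By Lemma \ref{lem:equiv}, $\phi_c$ is causal.

Conversely, assume that all $\phi_{i,c}$ are causal. Consider a point where $V$ is differentiable and $U\doteq\partial_xV\in E$, and let $c=w_i(U)$. There $\partial_x\phi_{i,c}=\eta_{i,c}(U)=0$ and $q_{i,c}(U)=0$. By Corollary \ref{cor:causal}(1),
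\[
0=\partial_t\phi_{i,c}=\ell_i(c)\cdot\big(\partial_tV+F(U)\big).
\]
As $i$ varies, the vectors $\ell_i(w_i(U))$ form a basis, so $\partial_tV=-F(U)$ a.e. Thus $U$ is a weak solution with datum $\partial_xV(\cdot,0)$. Finally, \eqref{ENT} is Lemma \ref{lem:mpent} for $f=\phi_{i,c}$.
\end{proof}

\subsection{Monotone fields}

Fix a monotone field and a weak solution $U$. We have
\begin{equation}\label{ORD}
D\phi_c=\eta_c(U)\,\big(1,-s_c(U)\big),\qquad\partial_c\eta_c<0,\qquad\partial_cs_c\ge0,\qquad|s_c|\le\Lambda .
\end{equation}
The next two lemmas use only \eqref{ORD}, the smooth dependence on $c$, and the fact that $U$ takes values in a compact set. In particular they do not need $I$ to be closed, which will be useful in Subsection \ref{ss:ler}.

\begin{lemma}\label{lem:upper}
The function $\phi_c$ is nonincreasing in time along the level curves of $\chi_c\doteq-\partial_c\phi_c$. Moreover, let $z\in S$, $y\in\R$ and $g(c)\doteq\phi_c(z)-\phi_c(y,0)$. If $c\in I$ is such that $g'(c)\,\eta_c(U)\ge0$ a.e.\ in $S$, then $g(c)\le0$.
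\end{lemma}

\begin{proof}
The derivative $\partial_x\chi_c=-\partial_c\eta_c(U)$ is bounded below by a positive constant, and $\partial_t\chi_c=\partial_c(s_c\eta_c)(U)$. Therefore
\begin{equation}\label{JAC}
\det D(\chi_c,\phi_c)=s_c\eta_c\,\partial_c\eta_c-\eta_c\,\partial_c(s_c\eta_c)=-\eta_c^2\,\partial_cs_c\le0,
\end{equation}
and Lemma \ref{lem:inv} gives the first assertion.

Let $(y_c,0)$ be the initial point of the level curve of $\chi_c$ through $z$, so that $\phi_c(z)\le\phi_c(y_c,0)$. The number
\[
g'(c)=\chi_c(y,0)-\chi_c(y_c,0)
\]
has the sign of $y-y_c$. If $g'(c)=0$, then $y=y_c$. If $g'(c)>0$, then $y>y_c$ and, by assumption, $\phi_c$ is nondecreasing in $x$. If $g'(c)<0$, then $y<y_c$ and $\phi_c$ is nonincreasing in $x$. In all three cases $\phi_c(y_c,0)\le\phi_c(y,0)$, so $g(c)\le0$.
\end{proof}

The point of the next lemma is that the same $y$ works for all $c$.

\begin{lemma}\label{lem:lower}
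Suppose that $\partial_t|\eta_c(U)|+\partial_x(s_c(U)|\eta_c(U)|)\le0$ for all $c\in I$. Then for every $z=(x,t)\in S$ there is $y$ with $|y-x|\le\Lambda t$ and
\[
\phi_c(y,0)\le\phi_c(z)\qquad\text{for all }c\in I.
\]
\end{lemma}

\begin{proof}
By compactness of $[x-\Lambda t,x+\Lambda t]$, it is enough to consider finitely many values $c_1<\dots<c_m$. Write $\phi_j,\eta_j,s_j$ for $\phi_{c_j},\eta_{c_j}(U),s_{c_j}(U)$. For constants $\mu_j>0$, set
\[
f\doteq\sum_j\mu_j\phi_j,\qquad H\doteq\sum_j\mu_j|\eta_j|,\qquad K\doteq\sum_j\mu_js_j|\eta_j| .
\]
For $j<k$ we have $\eta_j\ge\eta_k$ and $s_j\le s_k$. Hence
\[
Hf_t+Kf_x=\sum_{j,k}\mu_j\mu_k\,\eta_j|\eta_k|(s_k-s_j)=\sum_{j<k}\mu_j\mu_k\,|\eta_j\eta_k|\,(\sgn\eta_j-\sgn\eta_k)(s_k-s_j)\ge0 .
\]
The other assumptions of Lemma \ref{lem:entmp} are clear, so every such $f$ satisfies the conditions of Lemma \ref{lem:equiv}.

Now let
\[
\Phi_N\doteq\frac1N\log\sum_j\exp\big(N(\phi_j-\phi_j(z))\big).
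\]
This is a smooth function of the Lipschitz functions $\phi_j$, with positive partial derivatives. Given $z_0\in S$, Taylor's formula yields $\mu_j>0$ such that $\Phi_N-\sum_j\mu_j\phi_j$ equals a constant plus $O(|\cdot-z_0|^2)$. So $\Phi_N$ and $\sum_j\mu_j\phi_j$ have the same subgradients at $z_0$. By Lemma \ref{lem:equiv}, $\Phi_N$ satisfies \eqref{MP}.

The same is then true of its uniform limit $\max_j(\phi_j-\phi_j(z))$. This function vanishes at $z$, and \eqref{MP} with $s=0$ gives the point $y$.
\end{proof}

\begin{prop}\label{prop:mon}
Let the $i$-th field be monotone, and let $V$ be the potential of an entropy solution. Then $Z=V(x,t)$ solves the $i$-th equation in \eqref{HL}. If $\tilde V$ is the potential of another entropy solution, then
\begin{equation}\label{est1}
\min_{c\in I_i}\ell_i(c)\cdot(V-\tilde V)\le\max_{I_i}|\ell_i|\ \sup_\R|V_0-\tilde V_0|\qquad\text{in }S.
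\end{equation}
\end{prop}

\begin{proof}
For $Z=V(x,t)$, the function minimized in \eqref{HL} is $g(c)=\phi_c(x,t)-\phi_c(y,0)$. Fix $y$, and let $c$ minimize $g$ on $[a,b]$. There are three possibilities: $g'(c)=0$; or $c=a$, $g'(a)>0$ and $\eta_a(U)\ge0$; or $c=b$, $g'(b)<0$ and $\eta_b(U)\le0$. In each case Lemma \ref{lem:upper} gives $\min g\le0$. By Lemma \ref{lem:lower}, $\min g\ge0$ for some $y$. This proves the first assertion.

Denote the left-hand side of \eqref{HL} by $\mathcal L_i(Z,V_0)$. Since the minimum of a sum is at least the sum of the minima,
\begin{equation}\label{super}
\mathcal L_i(Z,V_0)\ge\mathcal L_i(\tilde Z,\tilde V_0)+\min_{c\in I_i}\ell_i(c)\cdot(Z-\tilde Z)-\max_{I_i}|\ell_i|\ \sup_\R|V_0-\tilde V_0| .
\end{equation}
Taking $Z=V(x,t)$ and $\tilde Z=\tilde V(x,t)$ gives \eqref{est1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence is proved in Section \ref{s:approx}. Apply \eqref{est1} for every $i$, and again with $V$ and $\tilde V$ exchanged. Lemma \ref{lem:str}(4) then gives \eqref{STAB}. Two solutions with the same datum have potentials with $V_0=\tilde V_0$, so they coincide. Finally, if $Z$ and $\tilde Z$ both solve \eqref{HL}, then \eqref{super} and Lemma \ref{lem:str}(4) give $Z=\tilde Z$.
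\end{proof}

For a scalar law with strictly convex flux, one strictly convex entropy suffices for uniqueness \cite{PAN,DOW}. Here is the analogue for Temple systems.

\begin{corollary}\label{cor:finite}
Assume \eqref{T} and that all fields are monotone. For each $i$ with $\partial\lambda_i/\partial w_i\not\equiv0$ on $E$, fix a smooth $\psi_i>0$ on $I_i$. Let $U\in L^\infty(S,E)$ be a weak solution with
\[
\partial_tH_{i,\psi_i}(U)+\partial_xK_{i,\psi_i}(U)\le0
\]
for these $i$. Then $U$ is the entropy solution.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:char}, it suffices to show that each $\phi_c$ is causal. By \eqref{Lambda} and Lemma \ref{lem:inv}, the level curves of $\chi_c$ are $\Lambda$-Lipschitz. So Lemma \ref{lem:upper} shows that $-\phi_c$ satisfies \eqref{MP}. If the field is linearly degenerate, the determinant \eqref{JAC} vanishes, and the same argument applies to $\phi_c$.

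Otherwise, for $k\in I$ let $m_k\doteq|\eta_k|+\sgn(k-c)\,\eta_k\ge0$, and set
\[
H\doteq\int_I m_k(U)\,\psi_i(k)\,dk,\qquad K\doteq\int_I s_k(U)\,m_k(U)\,\psi_i(k)\,dk .
\]
This pair differs from $(H_{i,\psi_i}(U),K_{i,\psi_i}(U))$ by an affine combination of the equations \eqref{CL}, so $\partial_tH+\partial_xK\le0$. For $k\ne c$, we have $m_k(U)>0$ exactly when $k$ lies strictly between $c$ and $w_i(U)$. Therefore
\[
H\,\partial_t\phi_c+K\,\partial_x\phi_c=\int_I m_k\,\eta_c\,(s_k-s_c)\,\psi_i(k)\,dk\ge0 .
\]
Moreover, $H=0$ only where $w_i(U)=c$, and there $D\phi_c=0$. By Lemmas \ref{lem:entmp} and \ref{lem:equiv}, $\phi_c$ satisfies \eqref{MP}.
\end{proof}

\subsection{General fields}

Without monotonicity, the estimate for one field has an error that involves all the others. The error is small when the Riemann invariant of that field has small oscillation.

\begin{prop}\label{prop:small}
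There is a constant $A\ge1$, depending only on the system and on $E$, with the following property. Let $U,\tilde U$ be entropy solutions. Assume that $w_i(U)$ takes values in an interval $I'=[c_0,c_0+\omega]\subset I_i$, with $\omega>0$ and $2A\omega\le1$. Let $T>0$, and assume that
\[
M_0\doteq\sup_\R|V_0-\tilde V_0|\qquad\text{and}\qquad M\doteq\sup_{\R\times[0,T]}|V-\tilde V|
\]
are finite. Then
\[
\min_{c\in I'}\ell_i(c)\cdot(V-\tilde V)\le A(M_0+\omega^2M)\qquad\text{in }\R\times[0,T).
\]
\end{prop}

\begin{proof}
We may assume $M>0$. Choose $L\ge1$ such that $|\ell|,|\ell'|,|\ell''|,|\partial_c^2\eta_c|\le L$ and $\partial_c\eta_c\le-1/L$ on $I\times E$. Let $A\doteq3L^3$. For $z=(x,t)$ and $z'=(y,s)$ in $\R\times[0,T]$, define
\[
G(c)\doteq\phi_c(z)-\tilde\phi_c(z')+AM(c-c_0)^2,\qquad\Phi(z,z')\doteq\min_{c\in I'}G(c).
\]
The function $\Phi$ is Lipschitz.

\emph{Step 1: upper bounds.} Let $s=t$. By convexity, $V(x,t)-V(y,t)=(x-y)\hat U$ for some $\hat U\in E$ with $w_i(\hat U)\in I'$. Since $\eta_c$ is affine,
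\begin{equation}\label{G}
G(c)=(x-y)\,\eta_c(\hat U)+\ell(c)\cdot(V-\tilde V)(y,t)+AM(c-c_0)^2 .
\end{equation}
Choosing $c=w_i(\hat U)$, we see that $\Phi\le LM+AM\omega^2$ if $s=t$, and that
\begin{equation}\label{init}
\Phi\le LM_0+AM\omega^2\qquad\text{if }s=t=0 .
\end{equation}
In particular, $\Phi$ is bounded above on $(\R\times[0,T])^2$.

\emph{Step 2: the minimizer is unique if $|t-s|$ is small.} Let first $s=t$, and use \eqref{G}. If $|x-y|\ge3L^2M$, then on $I'$
\[
|G'|\ge|x-y|/L-LM-2A\omega M\ge M .
\]
If instead $|x-y|<3L^2M$, then
\[
G''\ge2AM-3L^3M-LM\ge M .
\]
Changing $s$ modifies $G$ by $O(|t-s|)$ in $C^2(I')$, uniformly in $x$ and $y$. So, for small $|t-s|$, the function $G$ is strictly monotone or strictly convex, and it has a unique minimizer $c$.

The function $G$ depends affinely on the vector $(z-z',V(z)-\tilde V(z'))$. A minimum of a compact family of affine functions is differentiable wherever the minimizer is unique. Since $V$ and $\tilde V$ are Lipschitz, it follows that at such a pair $(z,z')$ the function
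\begin{equation}\label{diff}
(\hat z,\hat z')\mapsto\Phi(\hat z,\hat z')-\phi_c(\hat z)+\tilde\phi_c(\hat z')\quad\text{is differentiable, with differential }0 .
\end{equation}

\emph{Step 3: doubling of variables.} For $\delta,\kappa>0$, let $\delta'\doteq\delta/(2\Lambda T^2)$ and
\[
P(z,z')\doteq\frac{(t-s)^2}{2\kappa}+\frac{\delta}{T-t}+\frac{\delta}{T-s}+\delta'\big(\sqrt{1+x^2}+\sqrt{1+y^2}\big).
\]
By Step 1, $\Phi-P$ attains its maximum on $(\R\times[0,T))^2$. For fixed $\delta$ we have $|t-s|=O(\sqrt\kappa)$ at the maximum point, so Step 2 applies when $\kappa$ is small.

Suppose that $t,s>0$ at this point. By \eqref{diff}, $-D_zP$ is a subgradient of $-\phi_c$ at $z$, and $-D_{z'}P$ is a subgradient of $\tilde\phi_c$ at $z'$. Theorem \ref{thm:char} and Lemma \ref{lem:equiv}(ii) give
\[
\frac{t-s}{\kappa}+\frac{\delta}{(T-t)^2}\le\Lambda\delta',\qquad\frac{s-t}{\kappa}+\frac{\delta}{(T-s)^2}\le\Lambda\delta' .
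\]
Adding these, we get $\delta/T^2\le\Lambda\delta'$, which is false. Hence $t=0$ or $s=0$, and by \eqref{init}
\[
\max(\Phi-P)\le LM_0+AM\omega^2+O(\sqrt\kappa).
\]
Evaluate $\Phi-P$ at an arbitrary pair $(z,z)$, and let $\kappa\to0$ and then $\delta\to0$. Since $\Phi(z,z)\ge\min_{c\in I'}\ell(c)\cdot(V-\tilde V)(z)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Existence is proved in Section \ref{s:approx}. We may assume $M_0<\infty$. Then $M<\infty$ for every $T$, because the potentials are Lipschitz.

If $w_i(U_0)\ge c$ a.e., then $\phi_{i,c}(\cdot,0)$ is nondecreasing. By Theorem \ref{thm:char} and Corollary \ref{cor:causal}(3), we get $w_i(U)\ge c$ a.e.\ in $S$. Upper bounds are preserved in the same way. So, for each field that is not monotone, $w_i(U)$ and $w_i(\tilde U)$ have oscillation at most $\omega$.

Take $\omega$ small. We apply Proposition \ref{prop:small} to these fields and Proposition \ref{prop:mon} to the others, and then repeat with $U$ and $\tilde U$ exchanged. By Lemma \ref{lem:str}(4),
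\[
M\le C_1(M_0+\omega^2M),
\]
with $C_1$ independent of $T$ and $\omega$. If $C_1\omega^2\le1/2$, we obtain \eqref{STAB}.
\end{proof}

\subsection{The Leroux system}\label{ss:ler}

Let $(\rho,u)$ be a bounded weak solution of \eqref{LER}. Its potentials $R$ and $W$ satisfy
\[
DR=(\rho,-\rho u),\qquad DW=(u,-\rho-u^2).
\]
For $c>0$ we set
\[
\phi_c\doteq\frac Rc+W-cx+c^2t,\qquad\eta_c\doteq\frac\rho c+u-c,\qquad s_c\doteq u+c .
\]
Then $D\phi_c=\eta_c\,(1,-s_c)$, $\partial_c\eta_c\le-1$ and $\partial_cs_c=1$. So \eqref{ORD} holds on any interval $I=(0,b]$, for $\Lambda$ large enough. Dividing \eqref{LENT} by $c$ gives the inequalities required in Lemma \ref{lem:lower}. As in Remark \ref{rem:all}, averaging over values of $c$ away from $0$ shows that \eqref{LENT} holds for any solution that dissipates all smooth convex entropies.

\begin{proof}[Proof of Theorem \ref{thm:ler}]
Let $(\rho,u)$ and $(\tilde\rho,\tilde u)$ be two solutions, whose potentials have the same initial values $R_0,W_0$. Fix $b$ so large that $\rho/b+|u|\le b$ and $\tilde\rho/b+|\tilde u|\le b$ a.e., and take $\Lambda\doteq2b$. Let $\mathcal N$ be the set of values that the monotone function $R_0$ takes more than once. This set is countable.

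\emph{Step 1: if $(R,W)(z)\ne(\tilde R,\tilde W)(z)$, then $R(z)=\tilde R(z)\in\mathcal N$.} Let $z=(x,t)$. Exchanging the two solutions, we may assume $W(z)\le\tilde W(z)$. The reflection $(x,u,R)\mapsto(-x,-u,-R)$ leaves $\rho$, $W$ and the family of inequalities \eqref{LENT} unchanged. So we may also assume $R(z)\le\tilde R(z)$.

Let $y$ be given by Lemma \ref{lem:lower} for the first solution, and set
\[
\alpha\doteq\tilde R(z)-R_0(y),\qquad\beta\doteq\tilde W(z)-W_0(y).
\]
Then, for all $c\in(0,b]$,
\begin{equation}\label{gler}
g(c)\doteq\tilde\phi_c(z)-\tilde\phi_c(y,0)=\frac\alpha c+\beta-c(x-y)+c^2t\ \ge\ \frac{\tilde R(z)-R(z)}{c}+\tilde W(z)-W(z)>0 .
\end{equation}
Multiplying by $c$ and letting $c\to0$, we get $\alpha\ge\tilde R(z)-R(z)\ge0$.

If $\alpha>0$, then $g$ attains its minimum on $(0,b]$. At the minimum point, either $g'=0$, or $c=b$ and $g'(b)<0$. Since $\eta_b\le0$, Lemma \ref{lem:upper} for the second solution gives $\min g\le0$, which contradicts \eqref{gler}. Hence $\alpha=0$, and
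\[
R(z)=\tilde R(z)=R_0(y).
\]
In particular $W(z)<\tilde W(z)$, and letting $c\to0$ in \eqref{gler} gives $\beta>0$.

We now use a second change of variables. For $\eps>0$,
\[
\det D(\tilde R+\eps x,\tilde W)=-(\tilde\rho+\eps)(\tilde\rho+\tilde u^2)+\tilde\rho\tilde u^2\le0 .
\]
By Lemma \ref{lem:inv}, there is $y_\eps$ with
\[
|y_\eps-x|\le bt,\qquad R_0(y_\eps)+\eps y_\eps=\tilde R(z)+\eps x,\qquad\tilde W(z)\le W_0(y_\eps).
\]
A limit point $y_*$ of $y_\eps$ as $\eps\to0$ satisfies $R_0(y_*)=\tilde R(z)$ and $\tilde W(z)\le W_0(y_*)$. Since $\beta>0$, we have $y_*\ne y$. Hence $R(z)\in\mathcal N$.

\emph{Step 2: the vacuum region.} By Step 1, $R=\tilde R$ everywhere. On the open set $O\doteq\{W\ne\tilde W\}\subset S$, the continuous function $R$ takes countably many values, so it is locally constant. Thus $\rho=\tilde\rho=0$ a.e.\ in $O$.

In $O$, \eqref{LENT} reduces to Kruzhkov's inequalities for the flux $u^2$. (The one with $c=0$ follows by continuity in $c$.) By Kruzhkov's doubling of variables \cite{KRU}, two bounded solutions of these inequalities satisfy
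\[
\partial_t|u-\tilde u|+\partial_x\big((u+\tilde u)|u-\tilde u|\big)\le0\qquad\text{in }\mathcal D'(O).
\]
The function $f\doteq W-\tilde W$ has $Df=(u-\tilde u)(1,-(u+\tilde u))$ in $O$. So Lemma \ref{lem:entmp} applies to it, with $H=|u-\tilde u|$ and $K=(u+\tilde u)H$.

We deduce that $\min\{f,0\}$ satisfies Lemma \ref{lem:equiv}(iii) at the points where $f<0$. At any other point $\min\{f,0\}$ attains its maximum, so a test function touching it from below has zero gradient there. Hence $\min\{f,0\}$ satisfies \eqref{MP}. It vanishes at $t=0$, so $f\ge0$. By symmetry $f=0$, and the two solutions coincide.
\end{proof}

\section{Approximate solutions}\label{s:approx}

We write the Lax--Friedrichs scheme at the level of potentials. Let $\Lambda$ be as in \eqref{Lambda}, let $h>0$ and $\tau\doteq h/\Lambda$, and consider the grid
\[
\Gamma_h\doteq\{(jh,m\tau):j,m\in\mathbb Z,\ m\ge0,\ j+m\text{ even}\}.
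\]
Set $V^h\doteq V_0$ at the grid points with $m=0$. For $(x,t+\tau)\in\Gamma_h$ with $t\ge0$, define
\begin{equation}\label{LF}
\begin{split}
U^h(x,t)&\doteq\frac{V^h(x+h,t)-V^h(x-h,t)}{2h},\\
V^h(x,t+\tau)&\doteq\frac{V^h(x+h,t)+V^h(x-h,t)}2-\tau F(U^h(x,t)).
\end{split}
\end{equation}
Then $U^h$ obeys the usual Lax--Friedrichs recursion. We extend it as a constant to each cell $[x-h,x+h)\times[t,t+\tau)$.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $U_k$ be entropy solutions converging weakly-$*$ to $U$. Their potentials, normalized by $V_k(0,0)=0$, are equi-Lipschitz. A subsequence converges locally uniformly to some $V$ with $\partial_xV=U$, and $U\in E$ a.e.\ because $E$ is closed and convex. Causality is preserved by locally uniform limits. By Theorem \ref{thm:char}, $U$ is an entropy solution.

We turn to the scheme. Define $\phi^h_c$ on $\Gamma_h$ by \eqref{phi}, with $V^h$ in place of $V$. By convexity, $U^h\in E$ at time $0$. Suppose that $U^h\in E$ at time $t$. Then $\phi_c^h(x+h,t)-\phi_c^h(x-h,t)=2h\,\eta_c(U^h(x,t))$. Using $q_c=s_c\eta_c$, we obtain from \eqref{LF}
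\begin{equation}\label{convex}
\phi_c^h(x,t+\tau)=\frac{1-\theta}2\,\phi_c^h(x+h,t)+\frac{1+\theta}2\,\phi_c^h(x-h,t),\qquad\theta\doteq\frac{s_c(U^h(x,t))}{\Lambda}\in[-1,1].
\end{equation}
So each new value lies between the two values from which it is computed. In particular, if $\phi_c^h(\cdot,t)$ is nondecreasing or nonincreasing on the grid, then so is $\phi_c^h(\cdot,t+\tau)$. Taking $c=a_i$ and $c=b_i$ and using Lemma \ref{lem:str}(1), we get $U^h\in E$ at time $t+\tau$. By induction the scheme is well defined and takes values in $E$.

By \eqref{LF}, the maps $V^h$ are Lipschitz on $\Gamma_h$ uniformly in $h$, and we extend them to equi-Lipschitz maps on $\overline S$. Any sequence $h\to0$ has a subsequence along which $V^h\to V$ locally uniformly. Then $V(\cdot,0)=V_0$, and $U^h$ converges weakly-$*$ to $\partial_xV\in E$.

Iterating \eqref{convex}, we see that $\phi_c^h(x,t)$ lies between the minimum and the maximum of $\phi_c^h(y,s)$ over the grid points at time $s$ with $|y-x|\le\Lambda(t-s)$. In the limit, every $\phi_{i,c}$ is causal. By Theorem \ref{thm:char}, $\partial_xV$ is an entropy solution with datum $U_0$.

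This also proves the existence statements in Theorems \ref{thm:main} and \ref{thm:gen}. When the entropy solution is unique, all the limit points coincide, and the whole family converges.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} S. I. Agafonov and E. V. Ferapontov, \emph{Systems of conservation laws from the point of view of the projective theory of congruences}, Izv. Math. 60 (1996).

\bibitem{ABC} G. Alberti, S. Bianchini and G. Crippa, \emph{Structure of level sets and Sard-type properties of Lipschitz maps}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 12 (2013).

\bibitem{ACFS} L. Ambrosio, G. Crippa, A. Figalli and L. V. Spinolo, \emph{Some new well-posedness results for continuity and transport equations, and applications to the chromatography system}, SIAM J. Math. Anal. 41 (2009).

\bibitem{BB} P. Baiti and A. Bressan, \emph{The semigroup generated by a Temple class system with large data}, Differential Integral Equations 10 (1997).

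\bibitem{BIA} S. Bianchini, \emph{Stability of $L^\infty$ solutions for hyperbolic systems with coinciding shocks and rarefactions}, SIAM J. Math. Anal. 33 (2001).

\bibitem{BDL} A. Bressan and C. De Lellis, \emph{A remark on the uniqueness of solutions to hyperbolic conservation laws}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{BG} A. Bressan and P. Goatin, \emph{Stability of $L^\infty$ solutions of Temple class systems}, Differential Integral Equations 13 (2000).

\bibitem{CKV} G. Chen, S. G. Krupa and A. F. Vasseur, \emph{Uniqueness and weak-BV stability for $2\times2$ conservation laws}, Arch. Ration. Mech. Anal. 246 (2022).

\bibitem{CF} G.-Q. Chen and H. Frid, \emph{Large-time behavior of entropy solutions of conservation laws}, J. Differential Equations 152 (1999).

\bibitem{PSY} \emph{Convex integration solutions to the $p$-system with one entropy}, preprint, arXiv:2612.47080.

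\bibitem{CL} M. G. Crandall and P.-L. Lions, \emph{Viscosity solutions of Hamilton--Jacobi equations}, Trans. Amer. Math. Soc. 277 (1983).

\bibitem{DG} C. M. Dafermos and X. Geng, \emph{Generalized characteristics, uniqueness and regularity of solutions in a hyperbolic system of conservation laws}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991).

\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. 62 (2004).

\bibitem{FT} J. Fritz and B. T\'oth, \emph{Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas}, Comm. Math. Phys. 249 (2004).

\bibitem{HEI} A. Heibig, \emph{Existence and uniqueness of solutions for some hyperbolic systems of conservation laws}, Arch. Rational Mech. Anal. 126 (1994).

\bibitem{JPP} F. James, Y.-J. Peng and B. Perthame, \emph{Kinetic formulation for chromatography and some other hyperbolic systems}, J. Math. Pures Appl. 74 (1995).

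\bibitem{KRP} S. G. Krupa, \emph{The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture}, preprint, arXiv:2609.09353.

\bibitem{KRU} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Math. USSR Sb. 10 (1970).

\bibitem{LT} R. J. LeVeque and B. Temple, \emph{Stability of Godunov's method for a class of $2\times2$ systems of conservation laws}, Trans. Amer. Math. Soc. 288 (1985).

\bibitem{LS} P.-L. Lions and P. E. Souganidis, \emph{Fully nonlinear stochastic partial differential equations: non-smooth equations and applications}, C. R. Acad. Sci. Paris S\'er. I Math. 327 (1998).

\bibitem{PAN} E. Yu. Panov, \emph{Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy}, Math. Notes 55 (1994).

\bibitem{SER} D. Serre, \emph{Solutions \`a variations born\'ees pour certains syst\`emes hyperboliques de lois de conservation}, J. Differential Equations 68 (1987).

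\bibitem{SERB} D. Serre, \emph{Systems of Conservation Laws 2}, Cambridge University Press, 2000.

\bibitem{TEM} B. Temple, \emph{Systems of conservation laws with invariant submanifolds}, Trans. Amer. Math. Soc. 280 (1983).

\bibitem{TIO} R. Tione, \emph{Critical points of degenerate polyconvex energies}, arXiv:2203.12284.

\end{thebibliography}

\end{document}
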